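\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\renewcommand{\O}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\mf}{\mathfrak}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Weighted blow-ups and singularities of tensor fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study singularities of tensor fields, and of polydifferential operators in general, on complex varieties of any dimension. We show that their log canonical thresholds are computed by weighted blow-ups, and that these thresholds satisfy the ascending chain condition. As a consequence, every tensor field becomes log canonical after finitely many weighted blow-ups, on a variety with klt singularities. Applications include a reduction of singularities for Poisson structures.
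\end{abstract}
\maketitle

\section{Introduction}

A weighting of a manifold assigns weights to local coordinates, and hence a weighted order of vanishing to every function. The associated graded algebra defines the \emph{weighted normal bundle}, a graded bundle which Loizides and Meinrenken realize as a subquotient of a higher tangent bundle \cite{LM,Mei}. A tensor field also has a weighted order, and a homogeneous leading part on this bundle. If the order is positive, the tensor field lifts to the weighted blow-up, where it can be divided by a power of the exceptional divisor. The resolution problem asks whether finitely many such steps remove all points at which a positive order can occur.

For functions this is the principalization theorem of Abramovich--Temkin--W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ}. For vector fields, the points to be removed are the zeros with nilpotent linear part. This was done by Seidenberg \cite{Sei} in dimension two, and by Panazzolo \cite{Pan} and McQuillan--Panazzolo \cite{MP} in dimension three. Panazzolo \cite{Pan2} has considered the elimination of unstable points for differential operators, with a solution in dimension two. Lapointe, Matviichuk, Pym and Zupancic \cite{LMPZ} use weighted blow-ups for Poisson desingularization in dimension three.

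In this article we treat tensor fields of any type, in any dimension, with no symmetry or integrability assumption. We regard a contravariant tensor field as a multilinear differential operator $\Phi$ on rational functions. Its order along a valuation $v$ is
\begin{equation}\label{eq:order}
v(\Phi)=\inf_{f_1,\dots,f_p\ne0}\Big(v\big(\Phi(f_1,\dots,f_p)\big)-\sum_i v(f_i)\Big).
\end{equation}
Let $X$ be a quasi-projective complex variety with klt singularities, for instance a smooth one, and let $A(v)$ denote the log discrepancy. A \emph{marked operator} on $X$ is a pair $(\Phi,D)$, where $D$ is a $\Q$-Cartier Weil divisor such that $\Phi$ takes regular functions to sections of $\O_X(-D)$. Put
\[
\phi(v)=v(\Phi)-v(D),\qquad \lct(X,\Phi,D)=\sup\{t\mid t\phi(v)\le A(v)\text{ for all }v\},
\]
where $v$ runs over the divisorial valuations with center on $X$. The marked operator is \emph{log canonical} if $\phi\le0$, that is, if its threshold is infinite.

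We allow the weighted normal bundle to be a cone with klt singularities; Example~\ref{ex:quadric} explains why. Thus a \emph{weighted blow-up} will mean a plt blow-up. This is a projective birational morphism $\pi\colon X_F\to X$ together with a prime divisor $F\subset X_F$, such that $-F$ is ample over $X$, the pair $(X_F,F)$ is plt, and no other divisor is exceptional. Locally, it is the strict transform of $X$ under an ordinary weighted blow-up of an ambient affine space. The \emph{transform} of $(\Phi,D)$ is the marked operator $(\Phi,\pi^*D+\phi(F)F)$. We shall prove (cf.~Theorems \ref{th:optimal} and \ref{th:main}):
\medskip

\noindent{\bf Theorem A.} If $\lct(X,\Phi,D)$ is finite, then it equals $A(F)/\phi(F)$ for the divisor $F$ of a weighted blow-up of $X$. In particular, it is rational.
\medskip

\noindent{\bf Theorem B.} Fix the dimension of $X$ and a bound for the number of derivatives in $\Phi$. Then there is no infinite strictly increasing sequence of thresholds.
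\medskip

\noindent{\bf Theorem C.} Every marked operator becomes log canonical after finitely many weighted blow-ups, each along a divisor with $\phi(F)>0$.
\medskip

The variety produced by Theorem C is klt, and it is $\Q$-factorial if $X$ is. We do not prove that it can be taken to be an orbifold, or that it can be chosen functorially.

Theorem A is an analogue of the Hilbert--Mumford criterion and of Kempf's theorem \cite{Kem}. For the multivector field of a foliation, the threshold measures the singularities of the adjoint structures of Spicer and Svaldi \cite{SS}. The ascending chain condition for such interpolated thresholds, and its relevance to resolution, were suggested by McKernan. The use of Koll\'ar components and bounded complements to test an inequality between valuations comes from K-stability \cite{LX,BLX}.

The difficulty is that $v(\Phi)$ is in general not the order of an ideal, so there is no log resolution to start from. We compare operators with simpler objects in two ways. On the log canonical places of a complement, $v(\Phi)$ is computed by functions, with bounded denominators (Section~\ref{sec:acc}). On any finite set of valuations, it is dominated, up to a small error, by the order of a product of Jacobian determinants (Section~\ref{sec:jac}). Both comparisons rest on the positivity theorems of Campana and P\u aun \cite{CP}. In Section~\ref{sec:HM} we combine them in an induction, using the extra scalar multiplication gained at each passage to a weighted normal cone.

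\section{Orders of operators}

\subsection{Conventions}
We use the terminology of \cite{KM}, inversion of adjunction, and the standard consequences of \cite{BCHM} for dlt modifications and for varieties of Fano type. At a point of a klt variety, the summation formula \cite{Tak} gives
\begin{equation}\label{eq:sum}
\lct(\mf a+\mf b)\le\lct(\mf a)+\lct(\mf b).
\end{equation}
Until Section~\ref{sec:res}, a \emph{valuation} is a positive rational multiple of the order along a prime divisor $F$ on some model. We write $F(\cdot)$ for this order, and $\mf a_k(F)$ for the ideal of functions with $F(f)\ge k$.

Let $K$ be a function field over $\C$. An \emph{operator of degree $\le m$} is a non-empty finite family $\Phi$ of non-zero polydifferential operators $K^p\to K$, with at most $m$ derivatives in each term. We allow $p=0$, so that generators of an ideal form an operator. The order $v(\Phi)$ is the minimum of \eqref{eq:order} over the family. On a normal variety, $\Phi$ is \emph{regular} if it takes regular functions to regular functions. This can be checked in codimension one.

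\subsection{Leading parts}
Given a transcendence basis $x_1,\dots,x_n$, put $\vartheta_i=x_i\partial/\partial x_i$ and expand $\Phi=\sum c_I\,\vartheta^{I_1}\otimes\dots\otimes\vartheta^{I_p}$.

\begin{lemma}\label{lem:mon}
Every real valuation satisfies $v(\Phi)\le\min_I v(c_I)$. Equality holds if the $x_i$ are coordinates on a smooth model in which $v$ is monomial.
\end{lemma}
\begin{proof}
We have $\Phi(x^{\alpha_1},\dots,x^{\alpha_p})/x^{\alpha_1+\dots+\alpha_p}=\sum c_I\alpha^I$. By interpolation, each $c_I$ is a rational linear combination of such expressions. In the monomial case, the $\vartheta_i$ do not decrease $v$.
\end{proof}

Consequently $F(\Phi)$ is an integer, and $v(\Phi)$ is piecewise linear on cones of monomial valuations. It is additive for tensor products and unchanged by finite field extensions. If $F(\Phi)\ge0$ then $\Phi$ is regular along $F$. If $\Phi$ is regular along $F$ then $F(\Phi)\ge-m$.

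The members of $\Phi$ of order $F(\Phi)$ induce the \emph{leading part} $\bar\Phi$, a homogeneous operator on $\gr_FK$. Suppose $G$ meets $F$ transversally, and $w_\eps=F+\eps G$ is the monomial valuation along a component of $F\cap G$. Let $\bar w$ be the induced valuation of $\gr_FK$. By the lemma,
\begin{equation}\label{eq:der}
w_\eps(\Phi)=F(\Phi)+\eps\,\bar w(\bar\Phi)\qquad(0\le\eps\ll1).
\end{equation}

\subsection{Germs with torus actions}\label{sub:germs}
A \emph{germ} $(Z,\eta)$ is an affine klt variety with $K_Z$ Cartier, an action of a torus $T$ with finite kernel, and the generic point $\eta$ of an invariant subvariety $\bar\eta$. We freely shrink $Z$ around $\eta$. The \emph{complexity} of the germ is $\dim Z-\dim T$. Its \emph{rank} is the dimension of the generic stabilizer on $\bar\eta$.

A \emph{valuation at $\eta$} is an invariant valuation whose center contains $\bar\eta$. By a monomial perturbation on an equivariant resolution, one can replace the center by any invariant subvariety of it, changing $A$ and finitely many orders arbitrarily little.

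A rational cocharacter $\zeta$ of $T$ defines a \emph{toric} valuation, which assigns to an eigenfunction its $\zeta$-weight. For invariant $v$, the sum $v+\zeta$ on eigenfunctions defines another invariant valuation. The order of an eigen-operator can be tested on eigenfunctions, so it is additive under this operation. The same holds for $A$, since $-A$ is the order of the multivector field dual to a generator of $K_Z$.

\section{Special valuations}

\subsection{Semistability}
A valuation $F$ at $\eta$ is \emph{special} if it is an lc place of a pair $(Z,\mf b^c)$ that is lc at $\eta$, with $\mf b$ an invariant ideal. All lc places of such a pair are invariant. A divisor is \emph{Koll\'ar at $\eta$} if it is the unique lc place of an lc pair near $\eta$. Equivalently, it is the divisor of a weighted blow-up near $\eta$. We will use the following facts; see \cite{LX,BLX}.
\begin{enumerate}
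\item[(S1)] If $F$ is special, then $Z_F=\operatorname{Proj}\bigoplus\mf a_k(F)$ is a variety with no exceptional divisor other than $F$. For divisible $k$, the ideal $\mf a_k(F)$ generates $\O(-kF)$ and has threshold $A(F)/k$.
\item[(S2)] If a pair on $Z$ is lc but not klt at $\eta$, then one of its lc places is Koll\'ar at $\eta$.
\item[(S3)] There is $N\ge2$, depending only on $\dim Z$, such that $(Z,\mf a_{NA(F)}(F)^{1/N})$ is lc at $\eta$ for all special $F$. This is boundedness of complements \cite[Theorem 1.8]{B1} for $(Z_F,F)$.
\item[(S4)] If $F$ is Koll\'ar, the \emph{weighted normal cone} $Z_0=\operatorname{Spec}\gr_F\O(Z)$ is a germ at the point $\eta_0$ of its zero section over $\eta$. If $F$ is toric then $Z_0=Z$. Otherwise the action of $T\times\Gm$ on $Z_0$ has smaller complexity.
\end{enumerate}
Toric valuations $\zeta$ at $\eta$ are special. Indeed, if $v\ge\lambda\zeta$ on $\O(Z)$, then $A(v)-\lambda A(\zeta)=A(v-\lambda\zeta)\ge0$.

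\begin{definition}
A \emph{structure} on a germ is a function $g(v)=\sum t_i\,v(\Phi_i)$, where $t_i\in\Q_{\ge0}$ and the $\Phi_i$ are regular operators whose members are eigenvectors for $T$. We put $a=A-g$. The structure is \emph{semistable} if $a\ge0$ on all special valuations at $\eta$.
\end{definition}

\subsection{Lifting to lc places}

\begin{proposition}\label{prop:lift}
Let $(X,B)$ be an lc pair, with $B$ not necessarily effective, and let $D$ be a $\Q$-Cartier Weil divisor. Suppose that $\Phi$ takes regular functions to $\O_X(-D)$, and that $G(\Phi)\ge G(D)$ for every component $G$ of $B$. Then $w(\Phi)\ge w(D)$ for every lc place $w$.
\end{proposition}
\begin{proof}
Take a log resolution containing $w$. Let $\Sigma$ be the reduced sum of the exceptional divisors and the strict transform of $B$. Over $X$, the divisor $K+\Sigma$ is equivalent to an effective divisor not containing $w$, so its MMP does not contract $w$. After finitely many steps with scaling we reach a $\Q$-factorial dlt model $\pi\colon(W,\Sigma)\to X$ on which $K_W+\Sigma$ is a limit of divisors movable over $X$ \cite[Theorem 2.3]{Fuj}. Let $D'$ be the strict transform of $D$ plus $\sum G(\Phi)G$, summed over the exceptional divisors. We must show $D'\ge\pi^*D$.

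Suppose not. Cutting down to a surface as in the proof of the negativity lemma, we find an exceptional $G$ and a curve $C$ with $D'\cdot C>0$, which is a general complete intersection in a very general fiber $G_x$ of $G\to\pi(G)$. Near $C$ the pair $(W,\Sigma)$ has normal crossing orbifold charts. In these charts, some member of $\Phi$ is a logarithmic operator with values in $\O(-D')$ that does not vanish along $G$. The top symbol of its restriction to $G$ gives a non-zero map
\[
\Omega_W^1(\log\Sigma)^{\otimes k}|_{G_x}\longrightarrow\O(-D')|_{G_x}.
\]
The bundle $\Omega^1_W(\log\Sigma)|_{G_x}$ is an iterated extension of trivial bundles and the orbifold cotangent bundle of the lc pair $(G_x,\operatorname{Diff})$. The log canonical divisor of this pair is pseudo-effective. By \cite[Theorem 1.3]{CP}, applied on a log resolution, quotients of tensor powers of its orbifold cotangent bundle have non-negative degree on $C$. Hence $D'\cdot C\le0$, a contradiction.
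\end{proof}

\begin{lemma}\label{lem:compare}
Let $S$ be zero, or a prime Cartier divisor with $S(\Phi)\ge0$. Let $F\ne S$ be special and $k$ divisible. If $\Phi$ is regular and $w$ is an lc place of an lc pair $(Z,S,\mf a_k(F)^c)$, then
\[
w(\Phi)\ge F(\Phi)\,w(\mf a_k(F))/k.
\]
In particular, some lc place $F'$ of $\mf a_k(F)^{A(F)/k}$ is Koll\'ar at $\eta$ and satisfies $g(F')/A(F')\ge g(F)/A(F)$ for all structures $g$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:lift} on $Z_F$, with $D=F(\Phi)F$ and the crepant boundary, which is supported on $S+F$. For the last statement take $S=0$ and use (S2).
\end{proof}

\subsection{Passing to the weighted normal cone}
Let $F$ be Koll\'ar at $\eta$. The leading parts $\bar\Phi_i$ define a structure $\bar g$ on $Z_0$. Put $\bar a=A_{Z_0}-\bar g$.

\begin{lemma}\label{lem:cone}
If $g$ is semistable and $a(F)=0$, then $\bar g$ is semistable.
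\end{lemma}
\begin{proof}
Let $\xi$ be the grading of $Z_0$. Then $\bar a(\xi)=a(F)=0$, so $\bar a$ is unchanged by adding multiples of $\xi$. Let $w$ be an lc place of $(Z_0,\mf b_0^c)$, not a multiple of $\xi$. Choose eigen-generators $b_i$ of $\mf b_0$, and eigen-generators $y_j$ of $\O(Z_0)$ over its degree zero part. Consider the polytope
\[
Q=\Big\{(\alpha,\beta)\ge0\ \Big|\ \sum\beta_i=c,\quad\sum\alpha_j\deg y_j+\sum\beta_i\deg b_i=A(F)\Big\}.
\]
For divisible $k$, let $\mf b_1$ be generated by the products $y^{k\alpha}b^{k\beta}$ at the vertices of $Q$. For any valuation $u$ at $\eta_0$, linear programming duality gives
\[
u(\mf b_1)/k=\max_\lambda\big(c\,(u+\lambda\xi)(\mf b_0)-\lambda A(F)\big),
\]
the maximum being over those $\lambda$ for which $u+\lambda\xi$ has a center on $Z_0$. The right side is at most $A(u)$, with equality for $u=w$. Thus $w$ is an lc place of the lc pair $(Z_0,\mf b_1^{1/k})$, and $\mf b_1$ is generated in the single degree $kA(F)$.

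Lift these generators to eigenfunctions in $\mf a_{kA(F)}(F)$, generating an ideal $\mf b$. By inversion of adjunction along $F\subset Z_F$, the pair $(Z,\mf b^{1/k})$ is lc at $\eta$. Moreover, up to scaling and multiples of $\xi$, the valuation $w$ is induced by a segment $w_\eps$ of its lc places starting at $F$. Since $a(w_\eps)\ge0$, formula \eqref{eq:der} gives $\bar a(w)\ge0$.
\end{proof}

\subsection{Passing to the blow-up}
Let $\eta'\in F\subset Z_F$ be an invariant point whose image specializes to $\eta$. Choose an eigenfunction $x$ generating $\O(-kF)$ at $\eta'$, and normalize a neighborhood of $\eta'$ in $K(s)$, where $s^k=x$. This cover is \'etale in codimension one, and a finite cover of $T$ acts on it. We obtain a germ $(Z^\sharp,\eta^\sharp)$ of the same dimension and complexity as $Z$, on which $S=\dv s$ is a plt divisor. We call it a \emph{chart} of the blow-up.

The operators $s^{-F(\Phi_i)}\Phi_i$ are regular, and define a structure $g^\sharp$. With $a^\sharp=A_{Z^\sharp}-g^\sharp$ we have
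\begin{equation}\label{eq:sharp}
a^\sharp(v)=a(v)+(1-a(F))\,v(s).
\end{equation}
Call $F$ \emph{good} if $a(F)=0$, and $\bar a\ge0$ on all valuations at $\eta_0$ whose center is not contained in the zero section.

\begin{lemma}\label{lem:adj}
Suppose $a(F)=0$, and let $v\ne S$ be special at $\eta^\sharp$. Then there is a segment $w_\eps=S+\eps G$ of valuations at $\eta^\sharp$ with
\[
a(w_\eps)\le\lambda\eps\,a(v)
\]
for a constant $\lambda>0$. For $\eps>0$ their centers lie in $S$ and in the center of $v$. In particular, if $F$ is good, then the structure $g^\sharp(v)+v(s)$ is semistable.
\end{lemma}
\begin{proof}
Let $\mf a=\mf a_k(v)$, and let $c$ be its threshold for $(Z^\sharp,S)$ at $\eta^\sharp$. Then $ck\le A_{Z^\sharp}(v)-v(s)$. By inversion of adjunction, $c$ is also the threshold of $\mf a|_S$. Hence a log resolution contains an lc place $G$ that meets $S$ over $\eta^\sharp$ and has $G(\mf a)>0$. The $w_\eps$ are lc places, so Lemma~\ref{lem:compare} gives
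\[
a(w_\eps)=c\,w_\eps(\mf a)-g^\sharp(w_\eps)\le\big(ck-g^\sharp(v)\big)\frac{w_\eps(\mf a)}k\le a(v)\frac{\eps\,G(\mf a)}k.
\]
If $a(v)<0$, then $\bar a(\bar w)<0$ by \eqref{eq:der}. As $\bar w$ vanishes on the leading part of $x$, its center is not in the zero section. So $F$ is not good.
\end{proof}

\subsection{Existence of a critical divisor}
Let $V\supseteq\bar\eta$ be an invariant subvariety. To \emph{truncate} a structure along $V$ is to add eigen-generators of $I_V^M$ to each $\Phi_i$. This preserves semistability. For $M\gg0$ it does not change the orders at a given valuation with center in $V$.

\begin{lemma}\label{lem:attain}
Suppose that $V=\bar\eta$, or that some toric valuation $\xi$ of $V$ has center $\bar\eta$. Let $g_\mu$, $\mu'\le\mu\le\mu''$, be structures with fixed operators, truncated along $V$, and with coefficients that are rational affine functions of $\mu$. Suppose $g_{\mu'}$ is semistable and $g_{\mu''}$ is not. Then there are a rational $\mu^*\in[\mu',\mu'')$ with $g_{\mu^*}$ semistable, and an invariant Koll\'ar divisor $F$ at $\eta$ with
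\[
a_{\mu^*}(F)=0>a_{\mu''}(F).
\]
The center of $F$ lies in $V$.
\end{lemma}
\begin{proof}
Put $\xi=0$ if $V=\bar\eta$. Let $\mu^*$ be the largest parameter with $a_{\mu^*}\ge0$ on special valuations. Choose special $F_j$ with $a_{\mu_j}(F_j)<0$, where $\mu_j\downarrow\mu^*$. By truncation $A(F_j)/F_j(I_V)$ is bounded, so the ideals $\mf b_j=\mf a_{NA(F_j)}(F_j)$ contain a fixed power $I_V^{M'}$.

Let $\mf b_j'$ be generated by $I_V^{M'}$ and the elements of $\mf b_j$ of $\xi$-weight $\le k$. Functions of large weight lie in a large power of $I_\eta$. By (S3) and \eqref{eq:sum}, the thresholds of the $\mf b_j'$ tend to $1/N$ as $k\to\infty$, uniformly in $j$. By the ascending chain condition \cite{HMX}, they equal $1/N$ for a fixed large $k$. So $F_j$ is an lc place of $(\mf b_j')^{1/N}$.

Choose eigenfunctions restricting to a transcendence basis of $\C(\bar\eta)$, and let $\kappa$ be the field they generate. Over $\kappa$, the part of $\O(Z)/I_V^{M'}$ of weight $\le k$ is finite-dimensional. The $\mf b_j'$ therefore define an ideal $\mf b^*$ over an ultrapower $\kappa^*$ of $\kappa$. Derivations extend to $\kappa^*$ termwise, and hence so do the operators. Take a log resolution of $\mf b^*$, and expand the operators as in Lemma~\ref{lem:mon} at each stratum. This is a finite amount of data, so by {\L}o\'s's theorem it specializes for almost all $j$.

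Along a subsequence, the complexes of lc places of the $(\mf b_j')^{1/N}$ are thus isomorphic, compatibly with $A$ and the orders of all operators. Subdivide so that these functions are linear, and let $j\to\infty$. Some ray has $a_{\mu^*}=0>a_{\mu''}$, and so $\mu^*$ is rational. Lemma~\ref{lem:compare} replaces this ray by a Koll\'ar divisor $F$ with the same properties. Its center lies in $V$ because $g_{\mu^*}(F)>0$.
\end{proof}

\section{The ascending chain condition}\label{sec:acc}

\subsection{Computing orders by functions}

\begin{lemma}\label{lem:nonvan}
Given $d$ and $\eps>0$, there is $k>0$ such that $h^0(kP)>0$ for every nef Weil divisor $P$ on a $\Q$-factorial $\eps$-lc projective variety $Y$ of Fano type and dimension $\le d$.
\end{lemma}
\begin{proof}
If $P$ is big, this is \cite[Theorem 1.1]{B3}, since $P-K_Y$ is pseudo-effective. Otherwise run the $K_Y$-MMP over the contraction defined by $P$. This preserves the hypotheses and the sections of multiples of $P$. So we may assume that there is a Mori fibration $f\colon Y\to Y'$ with $P$ trivial on its fibers.

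By \cite[Theorem 1.1]{B4}, the base $Y'$ is $\delta$-lc and the fibers over codimension one points have multiplicities at most $1/\delta$, where $\delta=\delta(d,\eps)$. On a general fiber $P$ is torsion. Its order is bounded, because the corresponding cyclic cover is again an $\eps$-lc Fano variety, and these are bounded \cite{B2}. Hence a bounded multiple of $P$ is linearly equivalent to $f^*P'$, with $P'$ a nef Weil divisor. Since $Y'$ is of Fano type, induction applies.
\end{proof}

\begin{proposition}\label{prop:fun}
There is $N'$, depending only on $\dim Z$, with the following property. Let $\Delta=\frac1N\dv f$ be an lc boundary on a germ $Z$, let $\Phi$ be regular of degree $\le m$, and put $\psi(w)=w(f^m\Phi)$. For every Koll\'ar divisor $F$ among the lc places of $\Delta$, there is $h\in\O(Z)$ such that
\[
w(h)\ge N'\psi(w)\ \text{ for all lc places }w,\qquad F(h)=N'\psi(F).
\]
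\end{proposition}
\begin{proof}
The operator $f^m\Phi$ has order $\ge0$ along each component of $\Delta$. Choose a $\Q$-factorial dlt modification $X_1$ such that $\psi$ is linear on each cone of lc places. Put $D_1=\sum\psi(G)G$, summed over the lc places on $X_1$. As $Z$ is klt, $X_1$ is of Fano type over $Z$. Let $(X_2,D_2)$ be the result of a $(-D_1)$-MMP over $Z$. For every lc place $w$, the negativity lemma and Proposition~\ref{prop:lift} give
\[
\psi(w)=w(D_1)\le w(D_2)\le\psi(w).
\]
Let $X$ be a $\Q$-factorial dlt modification of $X_2$ containing $F$, and let $P$ be the pull-back of $-D_2$. Then $P$ is nef over $Z$, and by the equalities just obtained it is integral.

Let $\Delta'$ be a boundary on $Z$ with unique lc place $F$, whose strict transform on $Z_F$ is a general ample divisor. Since $X\dashrightarrow Z_F$ is an isomorphism at the generic point of $F$, the transform of this divisor on $X$ is equivalent to an ample divisor plus an effective divisor not containing $F$. Perturbing $(1-\eps)\Delta+\eps\Delta'$, we get a plt pair $(X,F+B)$ with $-(K_X+F+B)$ ample over $Z$. So the general fiber $Y$ of $F$ over its center is of Fano type, and $H^1(X,\O(kP-F))=0$ for $k\ge0$ by Kawamata--Viehweg vanishing.

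The pair $(F,\Delta_F)$ given by adjunction has log discrepancies in $\frac1N\mathbb Z$. At the generic points of its lc centers $X$ is smooth. At its other codimension one points, the local class group of $X$ has some order $r$ with $1-1/r\le1-1/N$. Thus $N!P$ is Cartier at all these points.

Let $Y'\to Y$ be a $\Q$-factorial model extracting the divisors of log discrepancy $<1/N$ over a small $\Q$-factorialization of $Y$. These are lc places of $\Delta_F$. Hence $Y'$ is $\frac1N$-lc and of Fano type, and $N!P$ pulls back to a Weil divisor on it. By Lemma~\ref{lem:nonvan}, $N'P|_F$ has a non-zero section for a bounded multiple $N'$ of $N!$. By the vanishing above, it lifts to a section of $\O_X(N'P)$. This is the required function $h$.
\end{proof}

\subsection{Sequences of germs}

\begin{theorem}\label{th:acc}
Fix $n$, $m$, and rational affine functions $t_1(\mu),\dots,t_l(\mu)$. There is no infinite sequence of rational numbers $\mu_1<\mu_2<\cdots$, of $n$-dimensional germs $Z_j$ with operators $\Phi_{j1},\dots,\Phi_{jl}$ of degree $\le m$, and of special valuations $F_j$, such that
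\begin{enumerate}
\item[(a)] the structure on $Z_j$ with coefficients $t_i(\mu_j)\ge0$ is semistable,
\item[(b)] $a_{\mu_j}(F_j)=0$, and $a_\mu(F_j)<0$ for $\mu>\mu_j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose there is. On $Z_j$, let $\Delta_j=\frac1N\dv f$ for general $f\in\mf a_{NA(F_j)}(F_j)$. By (S3) it is lc. Its lc places are special and include $F_j$. On these places $\psi_i(w)=w(\Phi_{ji})+mNA(w)$. Hence $a_\mu$ is a positive multiple of $A-\sum c_i(\mu)\psi_i$ there, where
\[
c_i(\mu)=\frac{t_i(\mu)}{1+mN\sum_kt_k(\mu)}.
\]
Let $h_i$ be general among the functions with $w(h_i)\ge N'\psi_i(w)$ at all lc places, and put $\Gamma_j(c)=\frac1{N'}\sum c_i\dv h_i$.

Let $c=c(\mu_j)$. The lc places at which $w(\Gamma_j(c))/A(w)$ is maximal are the lc places of a pair $(1-\eps)\Delta_j+\eps'\Gamma_j(c)$. By (S2) one of them is Koll\'ar. There $w(h_i)=N'\psi_i(w)$ by Proposition~\ref{prop:fun}, so by (a) the maximum is at most $1$.

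The points $c(\mu_j)$ move monotonically along a line and converge to some $c^\infty$. Let $\rho_j$ be the minimum of $A(w)/w(\Gamma_j(c^\infty))$ over the lc places of $\Delta_j$. By the preceding paragraph $\liminf\rho_j\ge1$, and by (b) $\rho_j<1$. For small $\lambda$,
\[
\lct\big(Z_j,(1-\lambda)\Delta_j;\Gamma_j(c^\infty)\big)=\rho_j\lambda.
\]
By Han--Li--Qi \cite[Theorem 1.2]{HLQ}, such slopes satisfy the ascending chain condition when the dimension is fixed and the coefficients lie in a fixed set with the descending chain condition. This is a contradiction.
\end{proof}

\section{Jacobian tensors}\label{sec:jac}

A \emph{Jacobian tensor} is a function, or a product $P_1\otimes\dots\otimes P_l$ in which each $P_j$ is a rational multivector field spanning the top exterior power of an algebraically integrable foliation. This class is stable under finite field extensions and multiplication by functions.

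\subsection{Domination}

\begin{proposition}\label{prop:dom}
Let $\sigma$ be a regular contravariant eigen-tensor on $Z$. Let $v_1,\dots,v_e$ be invariant valuations, which need not have centers on $Z$. Assume $v_i(\sigma)>0$ whenever $v_i$ is a divisor of $Z$. Then for every $\eps>0$ there are $k>0$ and a regular Jacobian eigen-tensor $\tau$ with $v_i(\tau)\ge k(v_i(\sigma)-\eps)$ for all $i$.
\end{proposition}
\begin{proof}
Take an equivariant log resolution $(W,\Sigma)$ of a projective closure of $Z$, with $\Sigma$ consisting of the $v_i$, the exceptional divisors and the divisors at infinity. There is a big divisor $H$ supported on $\Sigma$. Put $\mathcal T=T_W(-\log\Sigma)$ and $L=-\sum_{G\subset\Sigma}G(\sigma)G$. Then $\sigma$ is a section of $\mathcal T^{\otimes p}\otimes\O(L)$.

We claim that $L$ lies in the closed cone generated by the effective classes and the classes $-c_1(\F)$, for invariant algebraically integrable $\F\subseteq\mathcal T$. If not, there is a movable class $\alpha$ with $L\cdot\alpha<0$ and $c_1(\F)\cdot\alpha\le0$ for all such $\F$. The subsheaf $\O(-L)\subset\mathcal T^{\otimes p}$ has positive slope. Maximal slopes are additive for tensor products \cite[Section 2]{CP}, so the maximal destabilizing subsheaf $\F\subseteq\mathcal T$ has positive slope. It is invariant by uniqueness, and involutive because $2\mu_{\min}(\F)>\mu_{\max}(\mathcal T/\F)$. Foliations of positive minimal slope are algebraically integrable \cite[Theorem 1.1]{CP}. This contradiction proves the claim.

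Hence, for any rational $\eps'>0$, some divisor $k(L+\eps'H)+\sum k_jc_1(\F_j)$ with $k>0$, $k_j\ge0$ has a non-zero section. We may take it to be an eigenvector. For small $\eps'$, it is the required tensor $\tau$.
\end{proof}

\subsection{Instability of Jacobian tensors}

\begin{proposition}\label{prop:jac}
Let $\eta$ have codimension $\ge2$, and let $g(v)=t\,v(\Phi)$ be a structure in which all members of $\Phi$ are Jacobian tensors. If $a(E)<0$ for some valuation $E$ at $\eta$, then $g$ is not semistable.
\end{proposition}
\begin{proof}
We may assume that $E$ has center $\bar\eta$. Put $c_k=k\lct_\eta(\mf a_k(E))$ and $c_\infty=\sup c_k\le A(E)$. Let $S_k$ be a special valuation computing this threshold, scaled so that $S_k(\mf a_k(E))=k$. Then $A(S_k)=c_k$. Moreover, for any fixed ideal $\mf u$,
\begin{equation}\label{eq:hull}
S_k(\mf u)\ge E(\mf u)\quad\text{for divisible }k.
\end{equation}
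It suffices to show that for each member $\tau=P_1\otimes\dots\otimes P_l$ and each $\delta>0$, we have $S_k(\tau)\ge E(\tau)-O(\delta)$ for divisible $k$. Fix a klt pair $(Z,\mf a^c)$, with $\mf a=\mf a_{k'}(E)$ and $cE(\mf a)>c_\infty-\delta$.

Consider one factor $P$, with foliation $\F$. By \cite{AK} there are a $\Q$-factorial modification $\pi\colon W\to Z$ and an equidimensional toroidal morphism $f\colon(W,\Sigma)\to(B,\Sigma_B)$ to a smooth base, inducing $\F$. (We construct these over a projective closure of $Z$.) We may assume that $\Sigma$ contains $E$ and all exceptional divisors, and that $\mf a\O_W=\O(-C)$. Let $\Sigma^v$ be the vertical part of $\Sigma$, and $\Sigma'$ the sum of its horizontal exceptional components. The foliated pair $(\F,\Sigma')$ is lc \cite{ACSS}, and $K_\F=K_W+\Sigma^v-f^*(K_B+\Sigma_B)$.

Let $D$ be the divisor of $P$ as a section of $\O(-K_\F-\Sigma')$. Put
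\[
L=-D-cC+H,\qquad R=K_W+\Sigma^v+\Sigma'-\pi^*K_Z-cC+H,
\]
with $H$ a small effective ample $\Q$-divisor. Then $R\ge0$, and $L$ is equivalent to $R$ over $B\times Z$. By \cite{BCHM}, $L$ has a minimal model $L'$ over $B\times Z$. Regard $-cC+H$ as the nef part of a generalized foliated pair. For an lc pair of this kind, with algebraically integrable foliation, every negative extremal ray is spanned by a curve tangent to the foliation; this is the cone theorem of \cite{CHLX}. Such curves are contracted in $B$, so $L'$ is nef over $Z$.

The function $u_P(v)=-v(L')$ lies between $-v(L)$ and $v(R-L)$. If $\omega$ generates $K_Z$, then $R-L$ is the divisor of the form $\iota_P\omega$ as a section of $f^*(K_B+\Sigma_B)$. Logarithmic forms have non-negative order, so $v(R-L)\le v(P)+A(v)$. For small $H$ we obtain
\[
u_P(v)\le v(P)+A(v),\qquad u_P(E)\ge E(P)+c_\infty-2\delta.
\]

Now let $u=\sum_ju_{P_j}$. It is given by a divisor that is anti-nef over $Z$. Since $\tau$ is regular, $u$ is non-negative on the divisors of $Z$, up to the arbitrarily small terms $H$. Adding a small principal divisor and a small ample divisor, we find an ideal $\mf u$ and an integer $e$ with $|v(\mf u)/e-u(v)|\le\delta A(v)$ for all $v$. By \eqref{eq:hull},
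\[
S_k(\tau)+l\,c_k\ge u(S_k)\ge u(E)-O(\delta)\ge E(\tau)+l\,c_\infty-O(\delta).
\]
Since $c_k\le c_\infty$, this is the desired inequality.
\end{proof}

\section{Criterion for instability}\label{sec:HM}

\begin{theorem}\label{th:HM}
If a structure on $(Z,\eta)$ is semistable, then $a(E)\ge0$ for every valuation $E$ at $\eta$.
\end{theorem}

We use induction on the complexity $d$, and for fixed $d$ on the rank $r$. So assume the theorem in complexity $<d$, and in complexity $d$ for rank $<r$. All germs below have complexity $d$ and rank $\le r$. By (S4) and Lemma~\ref{lem:cone}:
\begin{itemize}
\item[($*$)] for a semistable structure, every non-toric Koll\'ar divisor with $a(F)=0$ is good.
\end{itemize}
We first treat the toric case.

\subsection{Valuations away from the vertex}

\begin{lemma}\label{lem:vertex}
Suppose that $g$ is semistable, and that some toric valuation $\xi$ has center $\bar\eta$. Then $a(E)\ge0$ for every valuation $E$ at $\eta$ with center different from $\bar\eta$.
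\end{lemma}
\begin{proof}
Suppose $a(E)<0$. After a perturbation, the center $V$ of $E$ contains $\bar\eta$ as a divisor. Since $\xi$ acts non-trivially on $V$, the rank at the generic point of $V$ is $<r$. Multiplying $g$ by $1-\eps$, we may assume $a>0$ on the cone of toric valuations at $\eta$.

We construct a Jacobian structure with the same two properties. By the minimax theorem, the minimum defining each $\zeta(\Phi_i)$ can be replaced by a fixed rational convex combination, keeping $a>0$ on this cone. Take the corresponding tensor product of components of the principal symbols of the members of the $\Phi_i$. This is a regular eigen-tensor $\sigma$ such that, for some $q$,
\[
E(\sigma)>qA(E),\qquad\zeta(\sigma)<qA(\zeta)\quad\text{for all toric $\zeta$ at $\eta$}.
\]
Apply Proposition~\ref{prop:dom} to $E$ and to $\pm\zeta_i$, where the $\zeta_i$ form a general rational basis of cocharacters. None of the $\pm\zeta_i$ is a divisor of $Z$; for $\dim T=1$ this holds because $\eta$ has codimension $\ge2$. The two signs force the weight of $\tau$, divided by $k$, to be close to the weight of $\sigma$. Thus $g_1(v)=v(\tau)/kq$ satisfies $g_1(E)>A(E)$, and $g_1<A$ on the toric cone.

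Put $g_\mu=(1-\mu)g+\mu g_1$ and $\mu_0=0$. We have arranged the case $j=0$ of the following conditions on a germ $(Z_j,\eta_j)$.
\begin{enumerate}
\item[(i)] The toric valuation $\xi$ of the center $V_j$ of $E$ has center $\bar\eta_j$, a divisor in $V_j$.
\item[(ii)] The structure $g_{\mu_j}$ is semistable, and $g_1$ is given by Jacobian tensors.
\item[(iii)] For $\mu_j\le\mu\le1$, we have $a_\mu(E)<0$, and $a_\mu>0$ on toric valuations at $\eta_j$.
\end{enumerate}
Given these, truncate along $V_j$ without changing the orders at $E$. By Proposition~\ref{prop:jac}, $g_1$ is not semistable. Lemma~\ref{lem:attain} gives $\mu_{j+1}\in[\mu_j,1)$ and a Koll\'ar divisor $F$ with center $V_j$ or $\bar\eta_j$. By (iii) it is not toric, so by ($*$) it is good for $g_{\mu_{j+1}}$.

Suppose its center is $V_j$. Then the center of $E$ on the blow-up lies in $F$, and the chart at this center has rank $<r$. Lemma~\ref{lem:adj} and the induction hypothesis give $a_{\mu_{j+1}}(E)\ge0$, contrary to (iii).

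So the center of $F$ is $\bar\eta_j$. Let $Z_{j+1}$ be a chart at the center of $\xi$ on the strict transform of $V_j$, with the structures $g_\mu^\sharp$ and an extension of $E$. Then (i) holds by construction, and (ii) by Lemma~\ref{lem:adj}. Condition (iii) follows from \eqref{eq:sharp}, since $E(s)=0$ and $a_\mu(F)\le0$ for $\mu\ge\mu_{j+1}$.

Lemma~\ref{lem:adj} also gives $a^\sharp_{\mu_{j+1}}(v)\ge v(s)>0$ for special $v$ with center $\bar\eta_{j+1}$. The next divisor is of this kind, so $\mu_{j+2}>\mu_{j+1}$. The process never stops, contradicting Theorem~\ref{th:acc}.
\end{proof}

Applying Lemma~\ref{lem:vertex} to $\bar g$, which is semistable by Lemma~\ref{lem:cone}, we extend ($*$) to:
\begin{itemize}
\item[($**$)] for a semistable structure, every Koll\'ar divisor with center $\bar\eta$ and $a(F)=0$ is good.
\end{itemize}

\subsection{Proof of Theorem \ref{th:HM}}
Suppose $a(E)<0$. We may assume that $E$ has center $\bar\eta$. Let $q$ be a common denominator of the $t_i$. Let $\mf c$ be an invariant ideal such that $E$ is a divisor on its normalized blow-up. Consider
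\[
g_\mu(v)=g(v)+\tfrac1q\,v(\mf b)+\mu\,v(\mf c),
\]
where initially $\mf b$ is the unit ideal. After first multiplying $g$ by $1-\eps$, we have the case $j=0$, $\mu_0=0$ of the following conditions.
\begin{enumerate}
\item[(i)] $E$ has center $\bar\eta_j$, and is a divisor on the normalized blow-up of $\mf c$.
\item[(ii)] $a_{\mu_j}>0$ on special valuations with center $\bar\eta_j$.
\item[(iii)] $a_0(E)<0$.
\end{enumerate}
Given these, truncate along $\bar\eta_j$ with a large exponent. This preserves the conditions, and makes $g_{\mu_j}$ semistable. By (ii) and (iii), $E$ is not special. In particular it is not a divisor of $Z_j$, so $\mf c$ vanishes at $\eta_j$. Thus $g_\mu$ is not semistable for large $\mu$.

Lemma~\ref{lem:attain} gives $\mu_{j+1}$ and a Koll\'ar divisor $F$ with center $\bar\eta_j$. By (ii) we have $\mu_{j+1}>\mu_j$, and by ($**$) $F$ is good. The number $a_0(F)=\mu_{j+1}F(\mf c)$ is positive and lies in $\frac1q\mathbb Z$. Put $b=\max(0,1-a_0(F))<1$.

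Let $Z_{j+1}$ be a chart at the center of $E$. Its rank is $\le r$. Transform all operators, and multiply the transform of $\mf b$ by $s^{qb}$. By \eqref{eq:sharp}, the new function $a_\mu$ is
\[
a_\mu(v)+\big(1-b-a_\mu(F)\big)v(s).
\]
For $\mu=0$ the added term is $\le0$, which gives (iii). For $\mu=\mu_{j+1}$ it is $(1-b)v(s)$, and Lemma~\ref{lem:adj} gives (ii). Condition (i) persists. Again the process never stops, contradicting Theorem~\ref{th:acc}.\qed

\section{Resolution by weighted blow-ups}\label{sec:res}

Let $(\Phi,D)$ be a marked operator on a quasi-projective klt variety $X$, with $t=\lct(X,\Phi,D)<\infty$.

\subsection{Critical valuations}
We now admit real valuations, with the topology of pointwise convergence. The log discrepancy extends to a lower semicontinuous function \cite{JM,BFFU}. Since $v(f)\lct(f)\le A(v)$, the valuations with center on $X$ and $A\le1$ form a compact set. By \eqref{eq:order}, $\phi$ is upper semicontinuous.

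\begin{lemma}\label{lem:approx}
Let $v$ be a non-trivial real valuation with center $\bar\eta$ and $A(v)<\infty$. There are divisorial $w_i$ with center $\bar\eta$ such that $A(w_i)\to A(v)$, $w_i(I_\eta)\to v(I_\eta)$, and $\liminf\phi(w_i)\ge\phi(v)$.
\end{lemma}
\begin{proof}
Choose a normal crossing model $(W,\Sigma)$ with $A_{(W,\Sigma)}(v)<\eps$, and coordinates such that the $\vartheta_i$ frame $T_W(-\log\Sigma)$ at the center of $v$. Retract $v$ to a higher model on which $I_\eta$, $D$ and the coefficients $c_I$ are monomial, and perturb the weights to be rational. For the resulting $w$, Cramer's rule gives $w(\vartheta_i)\ge-A_{(W,\Sigma)}(w)>-\eps$. So $w(\Phi)\ge\min w(c_I)-m\eps$, and Lemma~\ref{lem:mon} concludes the proof.
\end{proof}

Thus $t\phi\le A$ on all real valuations. Call $v$ \emph{critical} if $0<t\phi(v)=A(v)<\infty$, and call its center a \emph{critical center}. By compactness, $t>0$ and critical valuations exist. The sets $\{v\mid v(I_V)>0\}$ are open, so all critical centers are contained in finitely many of them.

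\begin{proposition}\label{prop:generic}
Every critical center $\bar\eta$ is the center of a critical divisor that is Koll\'ar at $\eta$.
\end{proposition}
\begin{proof}
Near $\eta$, let $Z=\operatorname{Spec}\bigoplus_{i,j\in\mathbb Z}\O(iK_X+jD)$, with $T=\Gm^2$. This is a finite cover of $X\times T$, \'etale in codimension one. It is a germ on which $D$ has an equation $h$. Extend $h^{-1}\Phi$ to $Z$ by treating the coordinates of $T$ as constants. Invariant valuations of $Z$ correspond to valuations of $X$, with the same values of $A$ and $\phi$. Koll\'ar divisors descend, since a power of any eigenfunction is a unit times a function on $X$.

Truncate $h^{-1}\Phi$ along the preimage of $\bar\eta$, with a large exponent. By Lemma~\ref{lem:approx} and Theorem~\ref{th:HM}, the resulting structure with coefficient $\mu$ is semistable exactly for $\mu\le t$. Now apply Lemma~\ref{lem:attain}.
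\end{proof}

In particular $t$ is rational. It remains to extend the blow-up over the whole center.

\subsection{Extension over the center}

\begin{proposition}\label{prop:extend}
Let $F$ be a critical divisor that is Koll\'ar at the generic point of its center $V$. Let $B\subset V$ be the closed set of points at which it is not Koll\'ar. Then every component of $B$ is a critical center.
\end{proposition}
\begin{proof}
Let $\eta$ be a generic point of $B$, and suppose $\bar\eta$ is not a critical center. Pass to the finite index one cover for $K_X$ and $D$, and then to an \'etale neighborhood $Z$ of a point over $\eta$, again denoted $\eta$. We obtain a germ with trivial torus and a structure $g=t\phi\le A$. By Proposition~\ref{prop:generic}, $\bar\eta$ is not a critical center of $Z$ either.

By Stein factorization, we can arrange that $F$ splits into \emph{branches} $F_1,\dots,F_e$ whose fibers over $\eta$, on a resolution, are geometrically connected. Weighted blow-ups have connected fibers. So each proper generization of $\eta$ lies in the center of at most one branch, and that branch is Koll\'ar there.

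\smallskip
\emph{Step 1: each branch, say $F_1$, is Koll\'ar at $\eta$.} Let $\mf a=\mf a_k(F_1)$ and $c=A(F_1)/k$, with $k$ so divisible that $F_1$ is the only lc place of $\mf a^c$ at proper generizations of $\eta$. The function $g'(v)=\min(g(v),c\,v(\mf a))$ is a structure, and $g'(F_1)=A(F_1)$. Theorem~\ref{th:HM}, applied to $(1+\eps)g'$, gives special $S_i$ at $\eta$ with $A(S_i)=A(F_1)$ and $g'(S_i)\to A(F_1)$.

Any limit point of the $S_i$ is critical, so its center strictly contains $\bar\eta$. It satisfies $c\,v(\mf a)\ge A(v)=A(F_1)$, and hence equals $F_1$. Thus $S_i\to F_1$. Fix a log resolution $W$ containing $F_1$, with local equation $z$ for $F_1$. Then $S_i(z)\to1$ and $\eps_i=A_{(W,F_1)}(S_i)\to0$.

The next two paragraphs involve only ideals, so we extend the ground field and regard $\eta$ as a closed point, with ideal $\mf m$. Put $\lambda=NA(F_1)$. For $x\in F_1$ over $\eta$, let
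\[
\mf q_j(x)=\{f\in\O_{Z,\eta}\mid f\in(z^\lambda)+\mf m_x^j\}.
\]
The base change of $F_1$ to $\widehat\O_{Z,\eta}$ is regular and connected, hence irreducible. So the completions of the $\mf q_j(x)$ intersect in the completion of $\mf a_\lambda(F_1)$. By Chevalley's lemma, for each $p$ we have $\mf q_j(x)\subseteq\mf a_\lambda(F_1)+\mf m^p$ for large $j$. This condition is constructible in $x$, and the ground field is uncountable, so one $j$ works for all $x$.

Take $x$ over $\eta$ in the center of $S_i$. Let $u$ be the monomial valuation at $x$ giving weight $1$ to $z$ and weight $\delta=1/2j$ to the other coordinates. If $u(f)>0$, the pair $(W,(1-\delta)F_1+\frac\delta{u(f)}\dv f)$ is lc at $x$, as one sees by degenerating $f$ to a monomial of weight $u(f)$. Therefore
\[
S_i(f)\le\big(S_i(z)+\eps_i/\delta\big)\,u(f).
\]
For large $i$, every $f\in\mf a_\lambda(S_i)$ thus has $u(f)>\lambda-\frac12$, and so lies in $\mf q_j(x)$. By (S3), $\lct(\mf a_\lambda(F_1)+\mf m^p)\ge1/N$. Letting $p\to\infty$ in \eqref{eq:sum}, we see that $F_1$ is special at $\eta$.

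Lemma~\ref{lem:compare} now gives a critical Koll\'ar divisor among the lc places of $\mf a^c$. Its center is not $\bar\eta$, so it is $F_1$.

\smallskip
\emph{Step 2: there is only one branch.} Suppose $e\ge2$. Take a chart $Z^\sharp$ of the blow-up of $F_1$, at a generic point over $\eta$ of the intersection of $F_1$ with the center of $F_2$. By \eqref{eq:sharp}, the structure $g^\sharp(v)+v(s)$ has the same function $a$ as $g$. So $\bar\eta^\sharp$ is not a critical center for it. The chart is \'etale over $Z$ away from $s=0$. Hence Step 1 applies again, and after a further \'etale localization a branch of $F_2$ is special at $\eta^\sharp$. But then Lemma~\ref{lem:adj} produces a critical valuation with center $\bar\eta^\sharp$, a contradiction.

The blow-up of the unique branch descends to $X$. So $F$ is Koll\'ar at $\eta$, contrary to $\eta\in B$.
\end{proof}

\subsection{Raising the threshold}

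\begin{theorem}\label{th:optimal}
There is a non-empty finite sequence of weighted blow-ups along critical divisors, after which the threshold is strictly larger than $t$.
\end{theorem}
\begin{proof}
After a weighted blow-up along a critical divisor $F$, the function $A(v)-t\phi(v)$ increases by $v(F)$. So $t\phi\le A$ persists. The valuations that remain critical are exactly those whose center is not contained in the center of $F$.

We claim that for each critical center $V$, there is a sequence of such blow-ups over $V$ that removes all critical valuations with center in $V$. We use induction on $\dim V$. Choose $F$ by Proposition~\ref{prop:generic}, and let $B$ be as in Proposition~\ref{prop:extend}. Apply the induction hypothesis to the components of $B$, or their strict transforms, one after the other. The resulting variety is unchanged outside $B$, and has no critical center over $B$. By Proposition~\ref{prop:extend}, $F$ is now Koll\'ar at every point of its center. Blowing it up proves the claim.

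Apply the claim to the finitely many maximal critical centers. Afterwards $t\phi\le A$ holds, with no critical valuation. Since finite thresholds are attained, the new threshold exceeds $t$.
\end{proof}

The first blow-up in this sequence proves Theorem A.

\begin{theorem}\label{th:main}
In fixed dimension $n$ and degree $\le m$, the thresholds of marked operators satisfy the ascending chain condition. In particular, the finite ones are bounded by a constant $t_0(n,m)$. Every marked operator becomes log canonical after finitely many weighted blow-ups along divisors with $\phi(F)>0$.
\end{theorem}
\begin{proof}
Given a strictly increasing sequence of finite thresholds, the proof of Proposition~\ref{prop:generic} yields germs of dimension $n+2$ contradicting Theorem~\ref{th:acc}, with $l=1$ and $t_1(\mu)=\mu$. Hence the threshold becomes infinite after finitely many applications of Theorem~\ref{th:optimal}.
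\end{proof}

\section{Application: Poisson structures and other tensor fields}

Let $\pi\ne0$ be a Poisson structure on a smooth quasi-projective variety $M$, marked with $D=0$. Each blow-up in Theorem C increases $D$. We obtain a projective birational morphism $X\to M$, with $X$ $\Q$-factorial and klt, such that $\pi$ lifts to a regular Poisson structure on $X$. There is an effective divisor $D$ with
\[
\{\O_X,\O_X\}\subseteq\O_X(-D),\qquad v(\pi)\le v(D)\ \text{ for all }v.
\]
The same applies to multivector fields, to co-metrics, and to finite families of vector fields.

A rational tensor field $\sigma$ with $q$ covariant indices is covered by the identification $\Omega^1\cong\wedge^{n-1}T\otimes\O(K_X)$. In this case we obtain a model on which $\sigma$ vanishes along a divisor $D$, possibly with negative coefficients, and $v(\sigma)\le v(D)+qA(v)$ for all $v$.

The bound $t_0$ shows that log canonicity is a Zariski open condition. Indeed, the union of the centers of valuations with $\phi>0$ equals the union of the centers of those with $A\le1$ and $\phi\ge1/t_0$. The latter valuations form a compact set, so this union is closed.

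\begin{example}\label{ex:quadric}
Ordinary weightings do not suffice in Theorem~\ref{th:HM}. Let $q$ be a non-degenerate quadratic form on $\C^3$, let $\pi$ be the Poisson structure given by $dq$ and the standard volume form, and put $\Phi=q\,\pi\otimes\pi$. Suppose $v$ is monomial in some coordinates at the origin, with weights $w_i\ge0$. Then $v(\pi)=v(q)-\sum w_i$. Since the Hessian of $q$ is invertible, $3v(q)\le2\sum w_i$. Hence $v(\Phi)\le0$.

However, $\Phi$ has order $1$ along the quadric $q=0$. This divisor is Koll\'ar at the origin, and its weighted normal cone is the singular variety $\{q=0\}\times\C$.
\end{example}

\end{document}
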